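# Decaying potentials that destroy the absolutely continuous spectrum: a counterexample to the multidimensional $L_2$ conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the operators $H(t)=-\Delta+tV$, $t>0$, in $L_2(\mathbb R^d)$, $d\ge2$. We construct a smooth potential $V\ge0$ such that $V(x)=O(|x|^{-2/3}\log^2|x|)$, $V\in L_p$ for every $p>d$, and the spectrum of $H(t)$ is purely singular continuous for every $t>0$. This disproves Simon's multidimensional $L_2$ conjecture in all dimensions $d\ge2$. For $d\ge3$ the threshold $p=d$ is sharp.

*Keywords:* Schrödinger operator, decaying potential, absolutely continuous spectrum, Gaussian beams.

## 0. Introduction

**1.** A decaying perturbation does not change the essential spectrum of a periodic Schrödinger operator. Two questions remain: what appears in the gaps, and what happens inside the bands. Korotyaev and Sloushch [KS] studied the first question on periodic graphs, for perturbations $\pm tV$ with $V\ge0$ in an $\ell_p$ class or decaying like $|x|^{-d/p}$. The second question is understood for fast decay, where scattering theory shows that the absolutely continuous spectrum survives. See [A] for $\mathbb R^d$ and [BS], [KM], [PR] for graphs.

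For slow decay and $d\ge2$, the second question has, to our knowledge, been open even for the simplest periodic operator, the Laplacian in $\mathbb R^d$. This is the case we treat. Simon [S2, Problem 8] conjectured that $-\Delta+V$ has absolutely continuous spectrum of infinite multiplicity on $[0,\infty)$ whenever
$$\int_{\mathbb R^d}|V(x)|^2|x|^{1-d}\,dx<\infty. \tag{0.1}$$
Condition (0.1) holds for bounded $V\in L_p$ with $p<2d$. It also holds if
$$|V(x)|\le C(1+|x|)^{-\gamma} \tag{0.2}$$
with $\gamma>1/2$. We prove the following.

*1) For every $d\ge2$ there is a smooth $V\ge0$ that satisfies (0.2) for all $\gamma<2/3$, belongs to $L_p$ for all $p>d$, and for which $-\Delta+tV$ has purely singular continuous spectrum for all $t>0$ (Theorem 1.1, Corollary 1.2).*

*2) In these decay classes, purely singular continuous positive spectrum is generic in the sense of Baire (Corollary 1.3).*

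**2.** For $d=1$ the absolutely continuous spectrum does survive. Christ and Kiselev [CK] and Remling [R] proved this under (0.2) with $\gamma>1/2$, and Deift and Killip [DK] proved it for $V\in L_2$. The exponent $1/2$ is optimal [KU]. By separation of variables, the same picture holds for radial potentials in any dimension.

For $d\ge2$ the known positive results need more than a bound on the size of $V$. Bourgain [B] treated random lattice potentials. Denisov [D1] and Laptev, Naboko and Safronov [LNS2] treated oscillating potentials. Perelman [Per] assumed a bound on the angular derivative. The paper [LNS1] covers $V\ge0$ with the first power of $V$ in (0.1). Further results are surveyed in [D2] and [DeK].

Embedded eigenvalues are a separate matter; see [GL] for the sharp power thresholds on $\mathbb Z^2$. Ionescu and Jerison [IJ] produced such eigenvalues with potentials concentrated near a thin tube. Tubes also appear below, but we must confine almost all of the outgoing flux, at almost all energies.

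**3.** As in the work of Pearson [Pea] and of Simon and Spencer [SS], our potential is a sum of widely separated barriers. A radial barrier that reflects a fixed interval of energies makes a definite contribution to (0.1). The new ingredient is a non-radial barrier, which we call a *mirror*, whose contribution is arbitrarily small.

A mirror resembles a lens array feeding a bundle of optical fibres. At radius $R$, a potential of size $O(1/R)$ gathers a spherical wave into finitely many narrow beams. It does so adiabatically, in the sense of Kato [K], and therefore at all energies of a given interval. The beams then follow thin waveguides out to a radius $L\gg R$, where the guides turn and join in pairs. A turn on the scale $L$ needs a guide of depth only about $L^{-2/3}$. The loops are congruent, so all beams return with the same phase and recombine into an incoming spherical wave. In the guides we use the classical Gaussian beams (see [BB]).

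**4.** We put $n=d-1$, $r=|x|$, $\omega=x/r\in\mathbb S^n$, $B_\rho=\{r<\rho\}$ and $I_N=[1/N,N]$. The energy is $k^2$, $k>0$. We fix $\chi\in C^\infty(\mathbb R)$ with $0\le\chi\le1$, $\chi=1$ on $(-\infty,1/2]$ and $\chi=0$ on $[1,\infty)$.

The results are stated in §1. Auxiliary facts are proved in §2. In §3 we construct the mirrors and prove the results.

## 1. Main result

Throughout, $d\ge2$ and all potentials are real.

**Theorem 1.1.** *Let $V_0\in C_0^\infty(\mathbb R^d)$ and $0<\varepsilon<1$. There is a function $0\le W\in C^\infty(\mathbb R^d)$, vanishing in $B_2$, with the following properties.*

*1) For $r\ge2$ we have $W(x)\le\varepsilon r^{-2/3}\log^2r$ and $|\nabla W(x)|\le\varepsilon r^{-1}\log r$.*

*2) $W\in L_p$ for every $p>d$, and $\|W\|_{L_p}\le\varepsilon$ for $p\ge d+\varepsilon$.*

*3) For every $t>0$, the operator $-\Delta+t(V_0+W)$ has no absolutely continuous spectrum and no positive eigenvalues.*

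**Corollary 1.2.** *There is a smooth $V\ge0$ that satisfies (0.2) for every $\gamma<2/3$, belongs to $L_p$ for every $p>d$, and satisfies*
$$\int_{\mathbb R^d} V^q|x|^{1-d}\,dx<\infty\quad\text{for every }q>1, \tag{1.1}$$
*such that for every $t>0$ the spectrum of $-\Delta+tV$ equals $[0,\infty)$ and is purely singular continuous. In particular, Simon's conjecture is false.*

**Corollary 1.3.** *Let $X$ be the completion of the real space $C_0^\infty(\mathbb R^d)$ in the norm $\sup(1+r)^\gamma|V|$ with $0\le\gamma<2/3$, or in the norm $\|V\|_{L_p}+\|V\|_{L_\infty}$ with $p>d$. For $V$ in a dense $G_\delta$ subset of $X$, the spectrum of $-\Delta+V$ in $(0,\infty)$ is purely singular continuous.*

**Comments.**

- For $d\ge3$ the threshold $p=d$ is sharp. Let $V\in L_p$ be bounded, with $p<d$. We may assume $p\ge2$. For Schwartz functions $f$, the dispersive estimate gives $\|Ve^{is\Delta}f\|=O(|s|^{-d/p})$. By Cook's method the wave operators exist, so the absolutely continuous spectrum is $[0,\infty)$.

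- By [LNS1], one cannot include $q=1$ in (1.1) when $d\ge3$.

- The power in the gradient bound is sharp. If $V\to0$ and $|\nabla V|=O(r^{-1-\delta})$ with $\delta>0$, the positive spectrum is purely absolutely continuous [L].

- Under (0.2) with $\gamma>1$ the absolutely continuous spectrum survives [A]. We do not decide the range $2/3\le\gamma\le1$.

- The rotation invariance of $\Delta$ is what makes the phases of all loops equal. We do not prove the analogue of Theorem 1.1 on periodic graphs.

## 2. Preliminaries

**1. The absolutely continuous part.** Let $H=-\Delta+tV$ with $V$ bounded. Let $P$ be the projection onto the absolutely continuous subspace of $H$ corresponding to $(0,\infty)$.

**Proposition 2.1.** *For almost every $k>0$ there is a linear map $Z(k)$ from the compactly supported functions in $L_2$ to $\ell_2$, bounded on each $L_2(B_\rho)$, such that*
$$\int_0^\infty\|Z(k)f\|^2dk=\|Pf\|^2, \tag{2.1}$$
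$$\int_{I_N}\|Z(k)\|_{L_2(B_\rho)\to\ell_2}^2\,dk\le C(d,N,\rho,\|tV\|_{L_\infty}), \tag{2.2}$$
$$Z(k)(H-k^2)w=0\quad\text{for all }w\in C_0^\infty(\mathbb R^d). \tag{2.3}$$

*Proof.* By the spectral theorem, there is a partial isometry $\mathcal F:L_2(\mathbb R^d)\to L_2(\mathbb R_+,dk;\ell_2)$ with $\mathcal F^*\mathcal F=P$ that turns $H$ into multiplication by $k^2$. The kernel of $e^{-H}$ is bounded by $e^{\|tV\|_\infty}$ times the kernel of $e^{\Delta}$. Hence $\mathbf 1_{I_N}\mathcal F\mathbf 1_{B_\rho}$ is a Hilbert–Schmidt operator, with norm controlled by the quantities listed in (2.2).

Its operator-valued kernel defines $Z(k)$, consistently in $N$ and $\rho$. This gives (2.1) and (2.2). For each fixed $w$, (2.3) holds for almost every $k$. Apply this to a countable $H^2$-dense subset of each $C_0^\infty(B_\rho)$, $\rho\in\mathbb N$, and extend by continuity. ∎

Let $k\mapsto g_k$ be a $C^1$ map from $I_N$ to some $L_2(B_\rho)$. For $\sigma\ge1$ put
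$$[g]_\sigma=\sup_{k\in I_N}\big(\sigma^{1/2}\|g_k\|+\sigma^{-1/2}\|\partial_kg_k\|\big).$$
The constant in the next estimate does not depend on the potential or on $\rho$.

**Proposition 2.2.** *We have $\int_{I_N}\|Z(k)g_k\|^2dk\le(1+N)[g]_\sigma^2$.*

*Proof.* For fixed $k$, apply the fundamental theorem of calculus to $k'\mapsto\|Z(k)g_{k'}\|^2$. It gives
$$\|Z(k)g_k\|^2\le\int_{I_N}\Big(|I_N|^{-1}\|Z(k)g_{k'}\|^2+2\|Z(k)g_{k'}\|\,\|Z(k)\partial_{k'}g_{k'}\|\Big)dk'.$$
Now integrate in $k$, and use the Cauchy–Schwarz inequality and (2.1). ∎

**2. Standing waves.** Let $Y_1,Y_2,\dots$ be a real orthonormal basis of spherical harmonics on $\mathbb S^n$, and put $\mu_j=\deg Y_j+(d-2)/2$. Let $h_j$ be the Hankel-type solution of
$$-h''(z)+(\mu_j^2-\tfrac14)z^{-2}h(z)=h(z),\qquad h_j(z)=e^{iz}(1+O(z^{-1})),\quad z\to+\infty.$$
This asymptotic formula may be differentiated. The function $r^{-n/2}h_j(kr)Y_j(\omega)$ solves $-\Delta u=k^2u$ for $r>0$. For $\Theta\in\mathbb R$ and a fixed $\rho>3$, put
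$$S_j(r;k,\Theta)=\operatorname{Re}\big(e^{-i\Theta}h_j(kr)\big),\qquad \chi_\rho(r)=1-\chi(r-\rho+2),$$
$$F_j(k,\Theta)=(-\Delta-k^2)\big(\chi_\rho\, r^{-n/2}S_jY_j\big).$$
The function $F_j$ is supported in $\{\rho-\frac32\le r\le\rho-1\}$ and depends continuously on $(k,\Theta)$.

**Proposition 2.3.** *Let $V_0\in C_0^\infty(B_{\rho-2})$ and $k,t>0$. For all but countably many $\Theta$, the functions*
$$(-\Delta+tV_0-k^2)\zeta,\quad \zeta\in C_0^\infty(B_\rho),\qquad\text{and}\qquad F_j(k,\Theta),\quad j\ge1,$$
*span a dense subspace of $L_2(B_\rho)$.*

*Proof.* Let $\Theta\notin\frac\pi4\mathbb Z$, and suppose that $v\ne0$ is orthogonal to all these functions. We may take $v$ real. It is a smooth solution of $(-\Delta+tV_0)v=k^2v$ in $B_\rho$.

For $\rho-2<r<\rho$, the function $v_j(r)=r^{n/2}\int v(r\omega)Y_j(\omega)\,d\omega$ solves the same radial equation as $S_j$. Integration by parts shows that $(v,F_j)$ equals, up to sign, the Wronskian $\mathcal W(v_j,S_j)$. Thus $v_j=c_jS_j(\cdot\,;k,\Theta)$. By unique continuation, the sequence $c=(c_j)$ is not zero.

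The asymptotics at infinity give
$$\mathcal W\big(S_j(\cdot\,;k,\Theta),S_j(\cdot\,;k,\tilde\Theta)\big)=k\sin(\tilde\Theta-\Theta). \tag{2.4}$$
The regular solution $(\pi kr/2)^{1/2}J_{\mu_j}(kr)$ equals $S_j$ with the phase $\pi\mu_j/2+\pi/4\in\frac\pi4\mathbb Z$. At $r=\rho-1$, this solution and its derivative are bounded uniformly in $j$. Taking its Wronskian with $v_j$, we get
$$|c_j|\le C\big(|v_j(\rho-1)|+|v_j'(\rho-1)|\big).$$
Hence $c\in\ell_2$.

Let $\tilde v$ and $\tilde c$ correspond in the same way to a phase $\tilde\Theta\not\equiv\Theta\pmod\pi$. Green's formula in $B_{\rho-1}$ and (2.4) give
$$0=\sum_j\mathcal W(v_j,\tilde v_j)=k\sin(\tilde\Theta-\Theta)\sum_jc_j\tilde c_j.$$
So distinct exceptional phases modulo $\pi$ give orthogonal nonzero vectors in $\ell_2$. There can be only countably many of them. ∎

**3. Adiabatic concentration on a torus.** Fix $U\in C^\infty(\mathbb R^n/\mathbb Z^n)$ with $U(z)=|z|^2$ for $|z|\le1/4$ and $U>0$ off $\mathbb Z^n$. Fix a smooth $\lambda\ge0$ with $\lambda(\tau)=0$ for $\tau\le1$ and $\lambda(\tau)=\tau^{8/3}$ for $\tau\ge2$.

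For $\Lambda\ge0$, let $E(\Lambda)$ be the lowest eigenvalue of $\mathsf h(\Lambda)=-\Delta_z+\Lambda U$ on the torus. Put
$$\phi^0_\Lambda(z)=(\sqrt\Lambda/\pi)^{n/4}e^{-\sqrt\Lambda|z|^2/2}.$$
Given a parameter $\Omega\ge1$, set $\Lambda(\tau)=t\Omega^2\lambda(\tau)$. Let $\Psi$ be the $\mathbb Z^n$-periodic solution of
$$2ik\,\partial_\tau\Psi=\Omega^5\tau^{-2}\,\mathsf h(\Lambda(\tau))\Psi,\qquad \Psi=1\ \text{ for }\tau\le1. \tag{2.5}$$
It is smooth in $(\tau,z,k,t)$. For $\tau\ge2$ put
$$\vartheta(\tau)=-\frac{\Omega^5}{2k}\left(\int_1^2E(\Lambda(\tau'))\frac{d\tau'}{\tau'^2}+\int_2^\tau n\sqrt{\Lambda(\tau')}\,\frac{d\tau'}{\tau'^2}\right).$$

**Proposition 2.4.** *For $k,t\in I_N$ and $2\le\tau\le3$,*
$$\big\|\Psi(\tau,\cdot)-e^{i\vartheta(\tau)}\phi^0_{\Lambda(\tau)}\big\|_{L_2([-1/2,1/2]^n)}\le C(d,N)\,\Omega^{-1}.$$

*Proof.* Let $\phi_\Lambda>0$ be the normalized ground state of $\mathsf h(\Lambda)$. Apply the IMS localization formula with one cutoff supported in $|z|<1/4$ and the other supported away from $\mathbb Z^n$. It shows that, for large $\Lambda$, the second eigenvalue is at least $(n+2)\sqrt\Lambda-C$. Since the ground state is always simple, the spectral gap is bounded below uniformly in $\Lambda\ge0$.

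The cut-off Gaussian $\phi_\Lambda^0$ is an approximate eigenfunction with eigenvalue $n\sqrt\Lambda$ and exponentially small error. Therefore
$$|E(\Lambda)-n\sqrt\Lambda|+\|\phi_\Lambda-\phi^0_\Lambda\|\le Ce^{-c\sqrt\Lambda}. \tag{2.6}$$

Write $\phi=\phi_{\Lambda(\tau)}$. Since $\partial_\tau\phi\perp\phi$, we may define $\phi^1=\tau^2(\mathsf h-E)^{-1}\partial_\tau\phi$, using the reduced resolvent. By the uniform gap, the first two $\Lambda$-derivatives of $\phi_\Lambda$ and of this resolvent are uniformly bounded. Hence $\|\phi^1\|+\|\partial_\tau\phi^1\|\le C\Omega^4$ for $1\le\tau\le3$.

Define $\tilde\vartheta$ by $\tilde\vartheta(1)=0$ and $\tilde\vartheta'=-\Omega^5E/(2k\tau^2)$. Put $\tilde\Psi=e^{i\tilde\vartheta}(\phi+2ik\Omega^{-5}\phi^1)$. Then $\tilde\Psi(1)=1$ and
$$\big(2ik\partial_\tau-\Omega^5\tau^{-2}\mathsf h\big)\tilde\Psi=-4k^2\Omega^{-5}e^{i\tilde\vartheta}\partial_\tau\phi^1.$$
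The evolution (2.5) is unitary, so $\|\Psi-e^{i\tilde\vartheta}\phi\|\le C/\Omega$. For $2\le\tau\le3$, (2.6) lets us replace $\phi$ by $\phi^0$ and $\tilde\vartheta$ by $\vartheta$, with error $O(\Omega^5e^{-c\Omega})$. ∎

**4. Gaussian beams in a curved guide.** Let $\Gamma(s)$ be a plane curve in $\mathbb R^d$, parametrized by arc length. Let $\mathbf e_1(s)$ be its unit normal in the plane, with $\mathbf e_1'=\kappa\Gamma'$. Let $\mathbf e_2,\dots,\mathbf e_n$ be constant orthonormal vectors orthogonal to the plane. In the coordinates $x=\Gamma(s)+\sum_l y_l\mathbf e_l$, the metric is $D^2ds^2+dy^2$, where $D=1+\kappa y_1$.

Given a smooth width $b(s)>0$, put
$$q=\Big(\frac{k^2\kappa b^4}{t},0,\dots,0\Big),\qquad \tilde y=y-q,\qquad \theta'=-\frac{n\sqrt t}{2kb^2}+\frac{k^3\kappa^2b^4}{2t},$$
$$A(s,y)=\Big(\frac{\sqrt t}{\pi b^2}\Big)^{n/4}\exp\Big(-\frac{\sqrt t\,|\tilde y|^2}{2b^2}+\frac{ikb'|\tilde y|^2}{2b}+ikq'\cdot\tilde y+i\theta\Big). \tag{2.7}$$
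Then $\|A(s,\cdot)\|_{L_2(\mathbb R^n)}=1$.

**Proposition 2.5.** *We have $(-\Delta+tb^{-4}|y|^2-k^2)(e^{iks}A)=e^{iks}(\mathcal E_1+\mathcal E_2)$, where*
$$\mathcal E_1=k^2\big(b''b^{-1}|\tilde y|^2+2q''\cdot\tilde y-|q'|^2\big)A,$$
$$\mathcal E_2=k^2(D^{-2}-1+2\kappa y_1)A-2ik(D^{-2}-1)A_s-D^{-2}A_{ss}+D^{-3}\kappa'y_1(ikA+A_s)-D^{-1}\kappa A_{y_1}.$$

*Proof.* In these coordinates
$$\Delta=D^{-2}\partial_s^2-D^{-3}\kappa'y_1\partial_s+\Delta_y+D^{-1}\kappa\partial_{y_1}.$$
So the claim is that
$$-2ikA_s-\Delta_yA+(tb^{-4}|y|^2-2k^2\kappa y_1)A=\mathcal E_1.$$
Divided by $A$, the left side is a quadratic polynomial in $\tilde y$. Put $\varpi=\sqrt t\,b^{-2}-ikb'/b$. The coefficient of $|\tilde y|^2$ is $ik\varpi'-\varpi^2+tb^{-4}=k^2b''/b$. The linear part is
$$(2k^2q''+2tb^{-4}q)\cdot\tilde y-2k^2\kappa\tilde y_1=2k^2q''\cdot\tilde y.$$
The constant term is
$$2k\theta'+n\sqrt t\,b^{-2}-k^4\kappa^2b^4/t-k^2|q'|^2=-k^2|q'|^2. \qquad ∎$$

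## 3. Proof of Theorem 1.1 and Corollaries 1.2, 1.3

**1. Mirrors.** The following proposition is the main step.

**Proposition 3.1.** *Let $\rho>3$ and let $N\ge2$ be an integer. There exist numbers $R^*$ and $L\ge N$, a function $0\le W\in C_0^\infty(\{\max(N,\rho)<r<R^*\})$, and real functions $\Theta_t\in C^1(I_N)$, $t\in I_N$, with the following properties.*

*a) $W\le N^{-1}r^{-2/3}\log^2r$ and $|\nabla W|\le N^{-1}r^{-1}\log r$ for $r\ge 2$. Also $\|W\|_{L_p}\le N^{-1}$ for $d+1/N\le p\le\infty$.*

*b) $|\Theta_t'(k)/L-1|\le1/N$ for $k,t\in I_N$.*

*c) Let $t\in I_N$, and let $V$ be any bounded potential equal to $W$ for $\rho-2<r<R^*$. Then the maps $Z(k)$ of the operator $-\Delta+tV$ satisfy*
$$\int_{I_N}\|Z(k)F_j(k,\Theta_t(k))\|^2dk\le1/N,\qquad j=1,\dots,N.$$

The proof occupies items 2–5. It uses four parameters, chosen in this order: $\Omega$ large, $\eta$ small, $R$ large, $L$ large.

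Constants $C$ and $c$ depend only on $d$ and $N$, while $C_\Omega$ may also depend on $\Omega$. The symbol $o(1)$ refers to $R\to\infty$ with $\Omega$ and $\eta$ fixed, and is uniform in $L$. Constants in $O(R^{-a})$, $a\ge0$, may depend on $\Omega$ and $\eta$. All estimates are uniform in $k,t\in I_N$ and $j\le N$.

**2. Construction of the mirror.** Put $\alpha=(\Omega^5R)^{-1/2}$ and $\tau=r/R$.

*The lens array.* Choose finitely many disjoint open patches of diameter at most $\eta$ that cover $\mathbb S^n$ up to a null set. On each patch use geodesic normal coordinates $\xi\in\mathbb R^n$. In them the metric differs from the Euclidean one by at most $C\eta$.

Take smooth functions $0\le\beta,\tilde\beta\le1$, compactly supported in the union of the patches, such that $\|1-\beta\|_{L_2(\mathbb S^n)}\le\eta$ and $\tilde\beta=1$ near $\operatorname{supp}\beta$. Put
$$W_1=\tilde\beta(\omega)\,\Omega^2\lambda(\tau)\,(\alpha r)^{-2}\,U(\xi/\alpha).$$

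*The rays.* In each chart, pair the cells $\alpha(\mathbf l+[-\frac12,\frac12]^n)$, $\mathbf l\in\mathbb Z^n$, by joining $\mathbf l$ to $\mathbf l+(1,0,\dots,0)$ when the first coordinate of $\mathbf l$ is even. Keep the pairs that meet $\operatorname{supp}\beta$. For large $R$ they lie where $\tilde\beta=1$, and there are at most $C\alpha^{-n}$ of them.

For a pair $\iota$, let $\omega_\iota\in\mathbb S^n$ be the centre of its first cell. Let $\omega_\iota'$ be a point within $C\eta\alpha$ of the centre of its second cell, at distance *exactly* $\alpha$ from $\omega_\iota$. For small $\eta$, the geodesic arcs $[\omega_\iota,\omega_\iota']$ are at mutual distance at least $\alpha/2$.

*The loops.* In a plane sector of angle $\alpha$, fix a drop-shaped simple loop $\Gamma_0(s)$, $0\le s\le2$, parametrized by arc length, that starts and ends at the vertex. We require the following:

- $\Gamma_0$ is smooth, and runs along one side of the sector for $s\le1/2$;
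- $\Gamma_0(2-s)$ is the reflection of $\Gamma_0(s)$ in the bisector;
- $|\Gamma_0(s)|\ge1/2$ for $1/2\le s\le3/2$.

Place a copy of $\Gamma(s)=L\Gamma_0(s/L)$ in each sector spanned by $\omega_\iota$ and $\omega_\iota'$.

*The guides.* Fix a smooth function $\ell_0$ on $[0,2]$ such that $\ell_0(2-s)=\ell_0(s)$, $\ell_0(s)=s$ for $s\le1/2$, and $1/2\le\ell_0\le1$ on $[1/2,3/2]$. For $R\le s\le2L-R$ put
$$\ell(s)=L\ell_0(s/L),\qquad b=\Omega^{-3}R^{1/6}\ell^{1/3},\qquad m=\frac b{20}\Big(\Omega^{1/2}+\log\frac\ell R\Big).$$
Around each loop take the tube $|y|\le2m(s)$, in the coordinates of §2, item 4.

For $s\le L/2$ we have
$$2m\le\tfrac1{10}\,\alpha R\,(s/R)^{1/3}\big(1+\log(s/R)\big)\le\alpha s/9.$$
On the rest of the loop, $m=O(L^{1/3}\log L)$ as $L\to\infty$. Hence for large $L$ the tubes are embedded and pairwise disjoint, and in them $\frac12\le D\le2$ and $\ell/3\le r\le3\ell$. Put $W_2=b^{-4}|y|^2\chi(|y|/2m)$ in the tubes and $W_2=0$ outside them. Finally, define
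$$W=\chi(\tau-3)\,W_1+\big(1-\chi(\tau-3)\big)W_2,\qquad R^*=4L.$$
This function is smooth, nonnegative, and supported in $\{R\le r\le3L\}$.

*Matching.* Let $2R\le r\le4R$, and let $\omega$ lie in a selected cell $\mathbf l$. Put $z=\xi/\alpha-\mathbf l$. Let $(s,y)$ be the coordinates along the ray of this cell, with $s$ measured from the origin. Then
$$|s-r|+\frac{|y|^2}{R}\le C\alpha^2R=C\Omega^{-5},\qquad \Big|\frac{|y|^2}{(\alpha r)^2}-|z|^2\Big|\le C\eta+o(1). \tag{3.1}$$
The parameters were chosen so that
$$\sqrt{\Lambda(\tau)}=\sqrt t\,\Big(\frac{\alpha r}{b(r)}\Big)^2,\qquad \frac d{dr}\vartheta(r/R)=-\frac{n\sqrt t}{2k\,b(r)^2}. \tag{3.2}$$
In particular,
$$\big|W-b^{-4}|y|^2\big|\le\frac{C_\Omega\eta+o(1)}R\qquad\text{for }|y|\le m,\quad 2R\le r\le4R. \tag{3.3}$$
For $|y|\le m$ and $r\ge4R$, the left side of (3.3) vanishes.

**3. The size of the mirror.** For $r\le4R$ we have $W_1\le C_\Omega R^{-1}$ and $|\nabla W_1|=O(R^{-3/2})$. If $\log R\ge\Omega^{1/2}$, then $m\le b\log\ell$, and so
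$$W_2\le4m^2b^{-4}\le C\Omega^6R^{-1/3}\,r^{-2/3}\log^2r,\qquad |\nabla W_2|\le Cmb^{-4}\le C\Omega^9R^{-1/2}\,r^{-1}\log r.$$
Differentiating $\chi(\tau-3)$ contributes $O(R^{-2})$ to $\nabla W$.

For $p=d+1/N$ we have
$$\int W^p\,dx\le C_\Omega R^{d-p}+C\alpha^{-n}\int_R^L(m^2b^{-4})^pm^n\,ds\le C_\Omega R^{d-p}\Big(1+\int_1^\infty\tau^{(n-2p)/3}(1+\log\tau)^{n+2p}\,d\tau\Big).$$
The last integral converges, because $2p-n>d+1\ge3$. Larger $p$ are covered by interpolation with $L_\infty$. Thus a) holds for large $R$, uniformly in all large $L$.

**4. Approximate solutions.** In each tube put $G=e^{iks}A\,\chi(|y|/m)$, where $A$ is given by (2.7) and $\theta(2R)=\vartheta(2)$. Define
$$\Theta=\Theta_t(k)=kL+\theta(L).$$
This phase is the same for all tubes, since they are congruent. With $\Omega,\eta,R$ fixed, we have $\partial_k\theta(L)=O(L^{1/3})$. This gives b) for large $L$.

The functions $b,m,\kappa,q$ are even about $s=L$. The functions $b'$, $q'$ and $ks+\theta(s)-\Theta$ are odd about $s=L$. Therefore
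$$e^{-i\Theta}G(2L-s,y)=\overline{e^{-i\Theta}G(s,y)}. \tag{3.4}$$

Fix $j\le N$ and put $c_\iota=\alpha^{n/2}(\beta Y_j)(\omega_\iota)$, so that $\sum_\iota c_\iota^2\le C$. We use three outgoing waves. The first two are
$$u_0=r^{-n/2}h_j(kr)Y_j,\qquad u_1=r^{-n/2}e^{ikr}\beta Y_j\,\Psi(\tau,\xi/\alpha).$$
The third, $u_2$, equals $c_\iota G(\min(s,2L-s),y)$ in the tube $\iota$ and vanishes outside the tubes. Put
$$u=\chi(\tau)u_0+\big(1-\chi(\tau)\big)\chi(\tau-2)u_1+\big(1-\chi(\tau-2)\big)u_2,\qquad w=\chi_\rho\operatorname{Re}(e^{-i\Theta}u).$$

The function $u_2$ is not smooth across the sections $s=L$. However, by (3.4), $\operatorname{Re}(e^{-i\Theta}u_2)=c_\iota\operatorname{Re}(e^{-i\Theta}G)$ in the whole tube. Hence $w\in C_0^\infty(\{\rho-2<r<R^*\})$.

Define $g=(-\Delta+tW-k^2)u$ pointwise, away from the origin and from the sections $s=L$. It vanishes for $r<R/2$. For $R>2\rho$ and $V$ as in c),
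$$(-\Delta+tV-k^2)w=F_j(k,\Theta)+\operatorname{Re}(e^{-i\Theta}g).$$
By (2.3), for almost every $k$,
$$\|Z(k)F_j(k,\Theta_t(k))\|\le\tfrac12\big(\|Z(k)g\|+\|Z(k)\bar g\|\big). \tag{3.5}$$
By Proposition 2.2, it now suffices to split $g$ into pieces whose norms $[\,\cdot\,]_\sigma$ have a small sum. Each piece may use its own scale $\sigma$.

**5. Estimates of the error.** For a function of the form $r^{-n/2}e^{ikr}a$, we call $a$ its *amplitude*. The operator $-\Delta-k^2$ acts on amplitudes as
$$-2ik\partial_r-\partial_r^2-r^{-2}\Delta_{\mathbb S^n}+\tfrac14n(n-2)r^{-2}. \tag{3.6}$$
We say that a piece of $g$ supported in $\{R/2\le r\le4R\}$ has *size* $\delta$ if its amplitude satisfies $\|a(r,\cdot)\|_{L_2(\mathbb S^n)}\le\delta/R$ and $\partial_ka=O(R^{-1})$. Such a piece has $[\,\cdot\,]_R\le C\delta+o(1)$. In (i)–(iv) below, the bound on $\partial_ka$ follows from the expansion of $h_j$, the smoothness of $\Psi$, and formulas (2.7) and (3.1).

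*(i) The shell $R/2\le r\le R$.* Here $W=0$ and $\Psi=1$. By (3.6), the amplitude of $g$ is
$$-2ikR^{-1}\chi'(\tau)(1-\beta)Y_j+O(R^{-2}).$$
This piece has size $C\eta+o(1)$.

*(ii) The error of $u_1$ for $R\le r\le3R$.* Here $W=W_1$. In each chart, the second-order coefficients of $\Delta_{\mathbb S^n}-\Delta_\xi$ are bounded by $C\eta$. Also $(\alpha r)^{-2}=\Omega^5R^{-1}\tau^{-2}$. So the amplitude of $(-\Delta+tW-k^2)u_1$ equals
$$R^{-1}\beta Y_j\big(-2ik\partial_\tau\Psi+\Omega^5\tau^{-2}\mathsf h(\Lambda(\tau))\Psi\big),$$
up to an error at most $C_\Omega\eta R^{-1}+O(R^{-3/2})$. The displayed term vanishes by (2.5). This piece has size $C_\Omega\eta+o(1)$.

*(iii) The gluing term $[-\Delta,\chi(\tau-2)](u_1-u_2)$.* Let $2\le\tau\le3$. By (2.7), (3.1) and (3.2), the amplitude of $\alpha^{n/2}G$ on a cell differs from $e^{i\vartheta(\tau)}\phi^0_{\Lambda(\tau)}(z)$, in the norm of $L_2(dz)$, by at most
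$$C\Omega^{-5}+Ce^{-c\Omega}+C_\Omega\eta+o(1).$$
The first term comes from the phase $k(s-r)+kb'|y|^2/(2b)$, and the second from the cutoff in $G$.

The function $\beta Y_j$ varies by $o(1)$ over a pair of cells. Apply Proposition 2.4 and sum over the cells. We find that the amplitude $a$ of $u_1-u_2$ satisfies
$$\|a(r,\cdot)\|_{L_2(\mathbb S^n)}\le C\Omega^{-1}+C_\Omega\eta+o(1).$$
Moreover, $a=O(1)$ and $\partial_ra=O(R^{-1})$. Hence the gluing term has amplitude $-2ikR^{-1}\chi'(\tau-2)a+O(R^{-2})$. Its size is $C\Omega^{-1}+C_\Omega\eta+o(1)$.

*(iv) The term $t(W-b^{-4}|y|^2)u_2$.* By (3.3), it has size $C_\Omega\eta+o(1)$.

It remains to estimate $\tilde g=(-\Delta+tb^{-4}|y|^2-k^2)G$ for $2R\le s\le L$. It suffices to consider one half of one tube, because the tubes are disjoint and $\sum c_\iota^2\le C$.

*(v) The straight part $2R\le s\le L/2$.* Here $\kappa=0$ and $q=0$. Proposition 2.5 gives $\mathcal E_1=k^2b''b^{-1}|y|^2A$ and $\mathcal E_2=-A_{ss}$. We have $|b''|\le Cbs^{-2}$ and $b^2\le s$, and consequently $\|A_{ss}(s,\cdot)\|\le Cb^{-4}$.

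The terms containing derivatives of the cutoff are supported in $|y|\ge m/2$. Their norm in $L_2(dy)$ is at most $Cb^{-2}e^{-c(m/b)^2}$. For large $R$, differentiation in $k$ costs at most a factor $Cs$. Therefore
$$\|\tilde g(s,\cdot)\|+s^{-1}\|\partial_k\tilde g(s,\cdot)\|\le C\big(b^2s^{-2}+b^{-4}+b^{-2}e^{-c(m/b)^2}\big).$$
For the piece with $\sigma\le s<2\sigma$, where $\sigma=2^lR$, this gives
$$[\,\cdot\,]_\sigma\le C\Big(\Omega^{-6}2^{-l/3}+\Omega^{12}R^{-1}2^{-l/3}+\Omega^62^{l/3}e^{-c(\Omega+l^2)}\Big).$$
The sum over all $l\ge1$ is at most $C\Omega^{-6}+o(1)$, whatever the value of $L$.

*(vi) The curved part $L/2\le s\le L$.* In this step the constants may depend on everything except $L$. We have $b\asymp L^{1/3}$, $q=O(L^{1/3})$ and $\kappa=O(L^{-1})$. Each derivative of these functions gains a factor $L^{-1}$.

Up to polynomial factors in $\tilde y/b$, which the Gaussian absorbs, we have
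$$y=O(L^{1/3}),\qquad A_{y_1}/A=O(L^{-1/3}),\qquad A_s/A=O(L^{-2/3}),\qquad A_{ss}/A=O(L^{-4/3}).$$
So every term of $\mathcal E_1$ and $\mathcal E_2$ is $O(L^{-4/3})$ in $L_2(\{|y|\le m\})$. Where the cutoff is differentiated, $|\tilde y|\ge m/2-|q|\ge cb\log L$ for large $L$. Those terms are therefore smaller than any power of $1/L$. Differentiation in $k$ costs a factor $O(L)$. Hence this piece has $[\,\cdot\,]_L=O(L^{-1/3})$.

The sum of the norms in (i)–(vi) is at most
$$C\Omega^{-1}+C_\Omega\eta+o(1)+O(L^{-1/3}).$$
We make it as small as we wish by choosing $\Omega$, $\eta$, $R$ and $L$ in turn. Now (3.5) and Proposition 2.2 give c). Proposition 3.1 is proved. ∎

**6. The effect of one mirror.** Fix $\rho>3$. Denote the objects given by Proposition 3.1 by $W^{(N)}$, $R_N^*$, $L_N$ and $\Theta_{t}^{(N)}$.

**Proposition 3.2.** *Let $V_0\in C_0^\infty(B_{\rho-2})$, $f\in L_2(B_\rho)$ and $\delta>0$, and let $I\subset(0,\infty)$ be a compact interval. The following holds for all sufficiently large $N$. If $t\in I$, $|V|\le\|V_0\|_{L_\infty}+1$, and $V=V_0+W^{(N)}$ in $B_{R_N^*}$, then for $H=-\Delta+tV$:*

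*1) $\operatorname{mes}\{k\in I:\|Z(k)f\|>\delta\}\le\delta$;*

*2) there is no $u$ with $Hu=k^2u$, $k\in I$, $\|u\|=1$ and $\|u\|_{L_2(B_\rho)}\ge1/2$.*

*Proof.* Suppose that one of the assertions fails along a sequence $N\to\infty$, for some potentials $V^{(N)}$ and couplings $t_N\to t\in I$. Write $Z_N(k)$ for the corresponding maps, and put $\Theta_N=\Theta^{(N)}_{t_N}$.

1) By (2.2), there is a $K$ independent of $N$ such that $\|Z_N(k)\|_{L_2(B_\rho)\to\ell_2}\le K$ outside a subset of $I$ of measure $\delta/3$.

Consider the set of $(k,\Theta)\in I\times(\mathbb R/2\pi\mathbb Z)$ for which
$$\Big\|f-(-\Delta+tV_0-k^2)\zeta-\sum_ja_jF_j(k,\Theta)\Big\|<\frac\delta{2K} \tag{3.7}$$
for some $\zeta\in C_0^\infty(B_\rho)$ and some finite sequence $(a_j)$. This set is open. By Proposition 2.3 it has full measure. So it contains a finite union $\mathcal K$ of closed rectangles with $\operatorname{mes}\mathcal K>2\pi(|I|-\delta/3)$.

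By compactness, finitely many choices of $\zeta$ and $(a_j)$ serve all points of $\mathcal K$. For large $N$ they also serve with $t_N$ in place of $t$. Choose $J$ so that, in all these choices, $|a_j|\le J$ and $a_j=0$ for $j>J$.

Suppose that $(k,\Theta_N(k))\in\mathcal K$ and $\|Z_N(k)\|_{L_2(B_\rho)\to\ell_2}\le K$. Since $V^{(N)}=V_0$ in $B_\rho$, (2.3) and (3.7) give
$$\|Z_N(k)f\|\le\frac\delta2+J\sum_{j\le J}\|Z_N(k)F_j(k,\Theta_N(k))\|.$$
By c), the last sum tends to zero in $L_2(I)$. By b), $\Theta_N'/L_N\to1$ uniformly, and $L_N\to\infty$. Thus $\Theta_N$ becomes equidistributed modulo $2\pi$ on every subinterval of $I$, and
$$\operatorname{mes}\{k\in I:(k,\Theta_N(k))\in\mathcal K\}\to(2\pi)^{-1}\operatorname{mes}\mathcal K>|I|-\delta/3.$$
Hence 1) holds for large $N$, a contradiction.

2) Suppose that such eigenfunctions $u_N$ exist. They are bounded in $H^2(\mathbb R^d)$, so a subsequence converges in $L_{2,\mathrm{loc}}$ to some $u\in L_2$ with $u\ne0$. Since $W^{(N)}=0$ in $B_N$, we have $(-\Delta+tV_0)u=k^2u$ for some $k\in I$. By Rellich's theorem and unique continuation, a smooth compactly supported potential has no positive eigenvalues. This is again a contradiction. ∎

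**7. Proof of Theorem 1.1.** Let $f_1,f_2,\dots$ be compactly supported functions that are dense in $L_2(\mathbb R^d)$. Starting from $V_0$, we define potentials $V_\nu\in C_0^\infty$ by induction.

Given $V_{\nu-1}$, choose $\rho_\nu>\nu+3$ so that $B_{\rho_\nu-2}$ contains the supports of $V_{\nu-1},f_1,\dots,f_\nu$ and all the balls $B_{R^*}$ of the previous steps. Take the mirrors corresponding to $\rho=\rho_\nu$. Choose $N_\nu\ge2^\nu/\varepsilon$ so large that Proposition 3.2 applies to $V_{\nu-1}$ and to each of $f_1,\dots,f_\nu$, with $I=I_{\nu+1}$ and $\delta=1/\nu$. Let $V_\nu$ be the sum of $V_{\nu-1}$ and the mirror with index $N_\nu$.

Let $W$ be the sum of all the chosen mirrors. Their supports are disjoint and go to infinity, so assertions 1) and 2) of the theorem follow from a).

The potential $V=V_0+W$ satisfies the hypotheses of Proposition 3.2 at every step. Fix $t>0$, a function $f_l$, and a compact interval $I\subset(0,\infty)$. For all large $\nu$,
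$$\operatorname{mes}\{k\in I:\|Z(k)f_l\|>1/\nu\}\le1/\nu.$$
Hence $Z(k)f_l=0$ almost everywhere. By (2.1) and density, $P=0$. The negative spectrum is discrete, because $V\to0$. So there is no absolutely continuous spectrum.

Finally, a normalized eigenfunction with a positive eigenvalue would contradict part 2) of Proposition 3.2 at every sufficiently late step. ∎

**8. Proof of Corollaries 1.2 and 1.3.** For Corollary 1.2, take $V_0=0$ and $V=W$. Since $V\ge0$ and $V\to0$, the spectrum of $-\Delta+tV$ is $[0,\infty)$, and $0$ is not an eigenvalue. By Theorem 1.1 the spectrum is purely singular continuous.

Given $q>1$, choose $a\in(1,d)$ with $qa>d$. Then $V^q\in L_a$ and $r^{1-d}\in L_{a/(a-1)}(\{r\ge2\})$. Hölder's inequality gives (1.1).

For Corollary 1.3 we use two results of Simon [S1, §1]. Consider a complete metric space of self-adjoint operators in which convergence implies strong resolvent convergence. Then the operators with no eigenvalues in a given closed set form a $G_\delta$ set. So do the operators with no absolutely continuous spectrum in a given open set.

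Apply these results to the operators $-\Delta+V$, $V\in X$, with the closed sets $I_N$ and the open set $(0,\infty)$. The intersection of the resulting $G_\delta$ sets is dense. Indeed, $C_0^\infty$ is dense in $X$, and for small $\varepsilon$ the function $W$ of Theorem 1.1 belongs to $X$ and has norm $O(\varepsilon)$. ∎
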